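\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.6cm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newcommand{\K}{\mathbb K}
\newcommand{\I}{\mathcal I}
\newcommand{\LL}{\mathfrak L}
\newcommand{\fph}{[\![\hbar]\!]}
\newcommand{\sint}{{\textstyle\int}}
\newcommand{\pr}[2]{\langle #1\,{}_\lambda\,#2\rangle}
\newcommand{\br}[2]{\{#1\,{}_\lambda\,#2\}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\an}{an}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}

\title{On the quantization of regular and elliptic vertex Poisson algebras}
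\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Butson and Nair describe the quantizations of a vertex Poisson algebra by an infinite tower of obstructions and torsors. We determine this tower to all orders for elliptic vertex Poisson algebras. Their quantizations are in bijection with gauge classes of deformations of the classical bracket whose Jacobi identity is twisted by $\hbar$ times one characteristic form. For a Hamiltonian operator with invertible leading coefficient the twist vanishes, so quantizations correspond to formal Poisson deformations. We also quantize degenerate brackets that are regular and have vanishing characteristic class. It follows that every finitely generated vertex Poisson domain has a quantization after inverting one element.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $R$ be a vertex Poisson algebra over a field $\K$ of characteristic zero, with bracket $\pi_0$. To \emph{quantize} $R$ is to find a topologically free $\hbar$-adic vertex algebra and an identification of its classical limit with $R$. Butson and Nair \cite[Theorem 1.1]{BN} show that the passage from one order in $\hbar$ to the next is obstructed by a class in a group $H^2_c(R)$, and that the possible extensions form a torsor for $H^1_c(R)$. For arc spaces of affine symplectic varieties they express these groups through de Rham cohomology. This leaves open which obstructions vanish, and what the set of formal quantizations is. There is no general formality theorem to appeal to, since Khan \cite{Kh} has found a bracket on an algebra of differential polynomials with no quantization.

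We answer both questions for elliptic brackets. Regard $\pi_0$ as a pairing on the $R[\partial]$-module $\Omega^1_R$. Let $P$ be the quotient of $\Omega^1_R$ by the radical, so that $P$ embeds in its dual $P^\vee$. We call $R$ \emph{regular} if $P$ is finitely generated and projective over $R[\partial]$, and $N=P^\vee/P$ is finitely generated and projective over $R$. We call $R$ \emph{elliptic} if in addition $R$ is formally smooth and $P=\Omega^1_R$. The symplectic algebras are the elliptic ones with $N=0$. Other elliptic examples are current algebras at nondegenerate level, the Virasoro bracket with nonzero central charge, and nondegenerate brackets of hydrodynamic type.

Write $\sint M=M/\partial M$. To a finitely generated projective $R[\partial]$-module $M$ we attach an \emph{anomaly class} $\an(M)\in H^3(\sint\Omega_R^\bullet)$. It is additive, vanishes on free modules, and transgresses the second Chern character. By a \emph{bracket} we mean a $\lambda$-bracket satisfying all the vertex Poisson axioms except possibly the Jacobi identity. We write $J_\pi$ for the Jacobiator of a bracket $\pi$, and $\pi^\sharp c$ for the evaluation of a form $c$ on Hamiltonian vector fields.

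\begin{theo}\label{main}
Let $(R,\pi_0)$ be an elliptic vertex Poisson algebra, and let $c\in\sint\Omega^3_R$ be a closed form representing $\an\big(\Omega^1_R\oplus(R[\partial]\otimes_RN)\big)$. There is a bijection $\pi\mapsto Q(\pi)$ from the gauge classes of brackets $\pi=\pi_0+\hbar\pi_1+\cdots$ satisfying
\begin{equation}\label{master}
J_\pi+\hbar\,\pi^\sharp c=0
\end{equation}
to the isomorphism classes of quantizations of $R$. In particular, $R$ has a quantization if and only if \eqref{master} has a solution.

Further, $Q$ is defined modulo $\hbar^n$ for every $n\geq1$. Every quantization modulo $\hbar^n$ is isomorphic to some $Q(\pi)$, and it extends modulo $\hbar^{n+1}$ if and only if the solution $\pi$ does.
\end{theo}

Thus the whole quantum contribution to the obstructions is the single form $c$. Gauge equivalence is described in Definition \ref{gaugedef}. When $c=0$ it is conjugacy by automorphisms of the differential algebra $R\fph$ that are the identity modulo $\hbar$. We obtain the correspondence predicted by Tamarkin's formality conjecture \cite{T} for the following brackets.

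\begin{coro}\label{operators}
Let $R$ be the algebra of functions on the arc space of an affine open subset of $\mathbb A^m$, with coordinates $u_1,\dots,u_m$. Let $\pi_0$ be a vertex Poisson bracket such that the matrix $\br{u_i}{u_j}$, of any degree in $\lambda$, has invertible leading coefficient. Then $R$ has a quantization, and the isomorphism classes of quantizations are in bijection with those of formal vertex Poisson deformations of $\pi_0$.
\end{coro}

Our construction also applies to degenerate brackets, with no smoothness assumption. For regular $R$, the exterior algebra $\wedge P$ is a quotient of the de Rham complex, and plays the role of the leafwise de Rham complex.

\begin{theo}\label{regular}
Let $R$ be a regular vertex Poisson algebra. If $\an(P)$ vanishes in $H^3(\sint\wedge P)$, then $R$ has a quantization.
\end{theo}

\begin{coro}\label{generic}
Let $R$ be any vertex Poisson algebra that is a domain and is finitely generated as a differential algebra. Then $R[a^{-1}]$ has a quantization for some nonzero $a\in R$.
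\end{coro}

Khan's example shows that the localization in Corollary \ref{generic} is necessary, and that the condition on $N$ cannot be dropped from either theorem; see Section \ref{khan}. For regular algebras that are not elliptic we prove only sufficiency, and give no classification.

\subsection{Relation to previous work}

The quantization problem was posed by Beilinson and Drinfeld \cite{BD} and by Li \cite{Li}. The closest works to ours are \cite{BN} and \cite{Kh}. Elliptic coisson structures are introduced in \cite{BD}, where first order quantizations are also studied. Principal classical $W$-algebras are quantized by field-theoretic methods in \cite{GWB}.

The second Chern character is the known obstruction to chiral differential operators \cite{GMS,BD}. Bressler \cite{Br} relates it to the Pontryagin classes of transitive Courant and vertex algebroids, and his results can be seen as a fibrewise linear precursor of \eqref{master}. That equation is the chiral form of the twisted Poisson equation of \v Severa and Weinstein \cite{SW}, whose gauge transformations we also use.

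The iteration in Section \ref{fedosov} is Fedosov's \cite{F}, in the generality of symplectic Lie algebroids due to Nest and Tsygan \cite{NT}. The finite dimensional counterparts of Theorem \ref{regular} and Corollary \ref{generic} are in \cite{F} and \cite{Do}. We add two ingredients. First, every regular vertex Poisson bracket comes from a \emph{symplectic} algebroid, by a variant of the Poincar\'e--Cartan form. Second, we run the iteration even when it is obstructed, and compare the resulting errors along two lines in a two-parameter family. This gives necessity and the classification without computing any cohomology.

\subsection{Outline}

Section \ref{prelim} fixes conventions. In Section \ref{weyl} we construct Weyl vertex algebras and the anomaly class, and in Section \ref{fedosov} we carry out the Fedosov construction with an error term. In Section \ref{algebroids} we construct the symplectic algebroid, and prove Theorem \ref{regular} and Corollary \ref{generic}. Theorem \ref{main} is proved in Section \ref{classification}. Section \ref{examples} contains the proof of Corollary \ref{operators} and further examples.

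\section{Differential algebraic preliminaries}\label{prelim}

\subsection{Bundles and pairings}

Let $R$ be a commutative differential $\K$-algebra. A \emph{module} is a left $R[\partial]$-module, and a \emph{bundle} is a finitely generated projective module. Tensor, exterior and symmetric products are over $R$, and $\Hom$ means module maps. For an $R$-module $N$ we put $\I N=R[\partial]\otimes N$. The facts in this subsection are checked on free modules and pass to direct summands. First, by looking at terms of highest order,
\begin{equation}\label{inj}
\partial\text{ is injective on }P\otimes M\text{ for any bundle }P\text{ and module }M.
\end{equation}

A \emph{pairing} of modules is a $\K$-bilinear map $\pr mn\in R[\lambda]$ such that, for $r\in R$,
\begin{align*}
\pr{\partial m}n&=-\lambda\pr mn,&\pr m{\partial n}&=(\lambda+\partial)\pr mn,\\
\pr{rm}n&=\langle m\,{}_{\lambda+\partial}\,n\rangle_\to\, r,&\pr m{rn}&=r\pr mn.
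\end{align*}
The arrow means that $\partial$ acts on $r$. A pairing of a module with itself is \emph{skew} if $\pr mn=-\langle n\,{}_{-\lambda-\partial}\,m\rangle$.

A bundle $P$ has a dual bundle $P^\vee$, such that pairings of $P$ with $M$ are the same as maps $M\to P^\vee$. The pairing is \emph{perfect} if this map is an isomorphism. There is a \emph{canonical element} $\sint\sum p_i\otimes p^i\in\sint(P\otimes P^\vee)$, given by dual bases when $P$ is free. Applying maps to it gives
\begin{equation}\label{dual}
\Hom(P,M)=\sint(M\otimes P^\vee),\qquad\Hom(P^\vee,M)=\sint(P\otimes M).
\end{equation}
We have $P^{\vee\vee}=P$, and $(\I N)^\vee=\I(N^*)$ if $N$ is finitely generated and projective over $R$.

A \emph{symplectic bundle} is a bundle $E$ with a perfect skew pairing. For $x\in\wedge^2E$, let $\hat x$ be its image under $ee'\mapsto e\otimes e'-e'\otimes e$. An element $\omega\in\sint\wedge^2E$ is \emph{nondegenerate} if $\hat\omega$ is the canonical element of a perfect pairing on $E$. This pairing is then skew.

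\subsection{Brackets}

A \emph{bracket} $\pi$ on $R$ is a skew pairing on $\Omega^1_R$. We put $\br ab=\pr{da}{db}$.

\begin{defn}
Let $P$ be the quotient of $\Omega^1_R$ by the radical of $\pi$. The bracket is \emph{regular} if $P$ is a bundle and $N=P^\vee/P$ is finitely generated and projective over $R$. It is \emph{elliptic} if moreover $P=\Omega^1_R$ and $R$ is formally smooth, that is, every square-zero extension of the differential algebra $R$ splits.
\end{defn}

We use test functions to suppress the variables $\lambda$. Adjoin constants $\lambda_i$ and central elements $t_i$ with $\partial t_i=\lambda_it_i$, all killed by $d$. The letter $f_i$ will denote a functional $\sint a_it_i$ with $a_i\in R$. Then
\[
\{f_1,f_2\}=\sint\{a_1\,{}_{\lambda_1}\,a_2\}t_1t_2,\qquad J_\pi(f_1,f_2,f_3)=\sum_{\rm cyclic}\{f_1,\{f_2,f_3\}\}.
\]
No information is lost, because $\sint\big(M[\lambda_1,\dots,\lambda_n]t_1\cdots t_n\big)\cong M[\lambda_1,\dots,\lambda_{n-1}]$.

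If $\Omega^1_R$ is paired with a module $M$, let $\iota_i$ be the odd derivation of $\wedge M$ that sends $m\in M$ to $\langle da_i\,{}_{\lambda_i}\,m\rangle t_i$. It commutes with $\partial$. For $x\in\sint\wedge^nM$ we put
\[
x(f_1,\dots,f_n)=\iota_n\cdots\iota_1x.
\]
When $M$ is $\Omega^1_R$ or $P$, we denote this operation by $\pi^\sharp x$.

\subsection{Quantizations}

Let $S$ be a local Artinian $\K$-algebra, and let $\hbar$ be an element of its maximal ideal. A \emph{structure} on an $S$-module consists of an element $1$, an operator $\partial$, a product, and an operation $\br ab=\sum_n\lambda^n\{a,b\}_n/n!$ polynomial in $\lambda$, all $S$-linear. Consider the following axioms.
\begin{enumerate}[(V1)]
\item The product has unit $1$ and derivation $\partial$, the operation $\br{\cdot}{\cdot}$ is sesquilinear and skew, and $ab-ba=\hbar\int_{-\partial}^0\br ab\,d\lambda$.
\item $(a_1a_2)a_3-a_1(a_2a_3)=\hbar\sum_{n\geq0}\big((\partial^{n+1}a_1)\{a_2,a_3\}_n+(\partial^{n+1}a_2)\{a_1,a_3\}_n\big)/(n+1)!$.
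\item $\br{a_1}{a_2a_3}=\br{a_1}{a_2}a_3+a_2\br{a_1}{a_3}+\hbar\int_0^\lambda\{\br{a_1}{a_2}\,{}_{\lambda'}\,a_3\}\,d\lambda'$.
\item The Jacobi identity.
\end{enumerate}
The \emph{defect} of a structure is the list of the differences between the two sides of these identities. Over a complete local ring we take inverse limits throughout, so polynomiality in $\lambda$ is required modulo each power of the maximal ideal.

For $\hbar=0$ these are the axioms of a vertex Poisson algebra. With $\hbar$ replaced by $1$ they are equivalent to the axioms of a vertex algebra, by a theorem of Bakalov and Kac \cite{BK}; see also \cite[\S1]{DSK}. Hence a quantization of $R$ is a structure on $R\fph$ with zero defect that reduces to the given one, its vertex algebra $\lambda$-bracket being $\hbar\br\cdot\cdot$. A quantization modulo $\hbar^n$ is such a structure on $R[\hbar]/\hbar^n$. Isomorphisms of quantizations are the identity modulo $\hbar$. We allow $1$ and $\partial$ to deform, but they are undeformed in the quantizations that we construct.

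\section{Algebras of the Weyl kind}\label{weyl}

By an \emph{algebroid} we mean an exterior algebra $A=\wedge A^1$ on a module $A^1$, with a differential $d$ commuting with $\partial$. The de Rham complex $\Omega_R=\wedge\Omega^1_R$ is an algebroid, and it maps to all others. In this section we fix an algebroid $A$ and a symplectic bundle $E$, and $\hbar$ is an indeterminate.

\subsection{The Weyl algebra}

A \emph{propagator} is a $\K$-bilinear map $G(e,e';z)\in R(\!(z)\!)$ on $E$ satisfying
\begin{gather*}
G(re,r'e';z)=(e^{z\partial}r)\,r'\,G(e,e';z),\qquad \Res_z e^{\lambda z}G(e,e';z)=\pr e{e'},\\
G(\partial e,e';z)=\partial_zG(e,e';z),\qquad G(e,\partial e';z)=(\partial-\partial_z)G(e,e';z),\\
G(e,e';z)=e^{z\partial}G(e',e;-z).
\end{gather*}
Propagators exist. Write $E$ as a summand of a free module and pull back the pairing. On basis vectors let $G$ be the polar part prescribed by the residue condition, and extend by the three linearity rules. Then restrict to $E$, and average the two sides of the last identity.

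Let $W=A\otimes\Sym E[\hbar]$, with $E$ even. For $u=a\,e_1\cdots e_m$ and $v=a'e'_1\cdots e'_n$, where $a,a'\in A$, we use Wick's formula as a definition, as in \cite{Bo}:
\[
Y(u,z)v=\sum_{M}\hbar^{|M|}\prod_{(i,j)\in M}G(e_i,e'_j;z)\cdot e^{z\partial}\Big(a\prod_{i\text{ unmatched}}e_i\Big)\cdot a'\prod_{j\text{ unmatched}}e'_j.
\]
Here $M$ runs over the partial matchings between $\{1,\dots,m\}$ and $\{1,\dots,n\}$.

\begin{lemma}\label{presentation}
This makes $W$ a vertex superalgebra. It is presented by the central differential subalgebra $A[\hbar]$ and the $\K[\partial]$-module $E$, with relations $r_{(-1)}e=re$ and $[e\,{}_\lambda\,e']=\hbar\pr e{e'}$.
\end{lemma}

\begin{proof}
The linearity rules for $G$ show that $Y$ is well defined and translation covariant. The vacuum axiom is clear. The product $Y(u,z)Y(v,w)x$ is a sum over partial matchings between the factors $e,e',e''$ of $u,v,x$. The three kinds of pairs contribute
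\[
G(e,e'';z),\qquad G(e',e'';w),\qquad e^{w\partial}G(e,e';z-w),
\]
where the last is expanded in nonnegative powers of $w$. The remaining factors are translated by $e^{z\partial}$, $e^{w\partial}$ and $1$. By the symmetry of $G$, exchanging $(u,z)$ with $(v,w)$ changes only the expansion and the Koszul sign. This proves locality.

Filter the algebra with the stated presentation by the number of factors from $E$. Its associated graded is a quotient of $A\otimes\Sym E[\hbar]$. The natural map to $W$ induces a left inverse to this quotient map, so it is an isomorphism.
\end{proof}

We put $\br uv=\hbar^{-1}[u\,{}_\lambda\,v]$. At $\lambda=0$ this makes $\LL=\sint W$ a Lie superalgebra, graded by degree in $A$, which acts on $W$ by derivations. We write $[x,\cdot]=\ad x$ for both the Lie bracket and the action. Give $A$, $E$ and $\hbar$ the \emph{weights} $0$, $1$ and $2$. The product has weight $0$ and the bracket has weight $-2$.

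The weight two part of $\LL$ is $\sint(A\otimes\Sym^2E)\oplus\hbar\sint A$, and $\ad$ kills the second summand. On the first, $\ad x|_E$ is the single contraction. So by \eqref{dual}, $\ad$ identifies the first summand with the skew-adjoint module maps $E\to A\otimes E$.

\subsection{The anomaly class}

A \emph{connection} on a bundle $M$ is a map $\nabla:M\to A^1\otimes M$ that commutes with $\partial$ and satisfies the Leibniz rule. Connections exist on free modules, hence on all bundles. Averaging a connection on $E$ with its dual, we obtain one that preserves the pairing. Fix such a $\nabla$. By Lemma \ref{presentation} it extends to an odd derivation of $W$ of weight zero, equal to $d$ on $A$.

The operator $\nabla^2$ is $A$-linear and skew-adjoint. Hence $\nabla^2=\ad\Phi$ for an element $\Phi\in\LL^2$ of weight two, unique up to $\hbar\sint A^2$. Since $\ad(\nabla\Phi)=[\nabla,\nabla^2]=0$, we have
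\begin{equation}\label{anomaly}
\nabla\Phi=\hbar c\qquad\text{for some }c\in\sint A^3.
\end{equation}
The form $c$ is closed, because $\nabla^2\Phi=[\Phi,\Phi]=0$. For $\gamma\in\LL^1$ put
\[
\nabla^\gamma=\nabla+\ad\gamma,\qquad\Phi^\gamma=\Phi+\nabla\gamma+\tfrac12[\gamma,\gamma].
\]
The Jacobi identity gives
\begin{equation}\label{bianchi}
(\nabla^\gamma)^2=\ad\Phi^\gamma,\qquad\nabla^\gamma\Phi^\gamma=\hbar c.
\end{equation}

The class $\alpha(E)=[c]\in H^3(\sint A)$ is independent of all choices. Indeed, $W$ with its weights is independent of $G$ by Lemma \ref{presentation}. Any other connection preserving the pairing is $\nabla^\gamma$ with $\gamma$ of weight two, so \eqref{bianchi} applies. Finally, adding $\hbar B$ to $\Phi$ adds $dB$ to $c$. This also shows that every representative of $\alpha(E)$ occurs in \eqref{anomaly}.

\begin{defn}
The \emph{anomaly class} of a bundle $M$ is $\an(M)=\frac12\alpha(M\oplus M^\vee)$, where $M\oplus M^\vee$ has the hyperbolic skew pairing.
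\end{defn}

\begin{lemma}\label{anlemma}
The class $\an(M)$ is additive in $M$, natural in $A$, and zero if $M$ has a flat connection. For a symplectic bundle, $\an(E)=\alpha(E)$.
\end{lemma}

\begin{proof}
Naturality is clear. For an orthogonal sum we can take $\Phi=\Phi_1+\Phi_2$, and for a flat connection $\Phi=0$. Let $\bar E$ be $E$ with the opposite pairing. By Lemma \ref{presentation}, the substitution $\hbar\mapsto-\hbar$ identifies the Weyl algebras of $E$ and $\bar E$. It reverses the sign of $\ad$, and therefore of $\Phi$, so $\alpha(\bar E)=\alpha(E)$. The diagonal and antidiagonal of $E\oplus\bar E$ are complementary isotropic submodules. Hence $2\an(E)=\alpha(E\oplus\bar E)=2\alpha(E)$.
\end{proof}

\section{Quantizations via Fedosov connections}\label{fedosov}

Let $S$ be local Artinian, with $\hbar$ in its maximal ideal. In this section $R$ is an $S$-algebra and everything is $S$-linear. We fix:
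\begin{enumerate}[(a)]
\item an algebroid $A$ such that $A^1$ is a bundle, and a nondegenerate $\omega\in\sint A^2$, not necessarily closed;
\item a symplectic bundle $E$, and $G,\nabla,\Phi,c$ as in Section \ref{weyl};
\item an isomorphism $y:A^1\to E$ of symplectic bundles.
\end{enumerate}

\begin{prop}\label{fedprop}
These data determine a structure $\mu$ on $R$, with the given $1$ and $\partial$, and an $S$-linear map $\Delta$ defined on $\sint A^3$. Both commute with base change in $S$, and:
\begin{enumerate}[(i)]
\item modulo $\hbar$, the product of $\mu$ is that of $R$, and its bracket is $\pr{da}{db}$;
\item the defect of $\mu$ is $\Delta(\hbar c-d\omega)$;
\item modulo $\hbar$, the Jacobi component of $\Delta(\eta)$ is $\eta(f_1,f_2,f_3)$ and its other components vanish, for every $\eta\in\sint A^3$.
\end{enumerate}
\end{prop}

\begin{proof}
Specialize the indeterminate of Section \ref{weyl} to $\hbar\in S$, and complete $W$ and $\LL$ in the degree of $\Sym E$. Let $F^m$ be the closed span of the images of the elements of weight at least $m$. This filtration is complete, and $W$ satisfies (V1)--(V4), with convergent sums.

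\emph{The connection.} Write $\hat\omega=\sint\sum e_i\otimes e^i$ and put $\theta=\sint\sum e^i\,y(e_i)\in\LL^1$. Then $\delta=\ad\theta$ is the Koszul differential $y(e)\mapsto e$, and $\frac12[\theta,\theta]=\frac12\delta\theta=\omega$. Let $\sigma$ be the projection onto $A^0\otimes\Sym^0E=R$. On $A^p\otimes\Sym^qE$ with $p+q>0$, let $\kappa$ be $(p+q)^{-1}$ times the odd $\Sym E$-linear derivation of the commutative product extending $y$. Put $\kappa=0$ on $R$. These operators commute with $\partial$, and
\[
\delta\kappa+\kappa\delta=1-\sigma,\qquad\kappa^2=0,\qquad\sigma\kappa=0,\qquad\kappa F^m\subset F^{m+1}.
\]
By iteration there is a unique $\rho\in F^2\LL^1$ with
\[
\rho=\kappa\big(\Phi-\nabla\theta+\nabla\rho+\tfrac12[\rho,\rho]\big).
\]
We call $\gamma=\rho-\theta$ the \emph{Fedosov element}. Put $D=\nabla^\gamma$, $K=\Phi^\gamma-\omega$ and $\eta=\hbar c-d\omega$. Then $\kappa K=\rho-\kappa\delta\rho=0$. By \eqref{bianchi}, $D^2=\ad K$ and $DK=\eta$.

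The operator $D+\delta=\nabla^\rho$ preserves the filtration, so $T=(1-\kappa\nabla^\rho)^{-1}$ exists. If $\kappa x=0$, then $x=\sigma x+\kappa\delta x$, which we rewrite as
\begin{equation}\label{recover}
x=T(\sigma x-\kappa Dx).
\end{equation}
In particular $K=-T\kappa\eta$. For $a\in R$ put $\tau a=Ta$. Then $\sigma\tau a=a$, and \eqref{recover} gives $\kappa D\tau a=0$. Applying \eqref{recover} to $D\tau a$, we find
\[
D\tau a=Z_\eta a,\qquad\text{where}\qquad Z_\eta a=T\kappa[T\kappa\eta,\tau a].
\]

\emph{The structure and its defect.} Let $\circ$ and $\bullet$ each stand for the normally ordered product or the bracket of $W$. Define $a\circ_\mu b=\sigma(\tau a\circ\tau b)$. The resulting bracket is polynomial in $\lambda$, since $\sigma F^m=0$ for large $m$. Part (i) follows from $\tau a\equiv a+y(da)$ modulo $F^2$.

The axioms (V1) hold because $\tau1=1$ and $\sigma,\tau$ commute with $\partial$. For $x$ of degree zero, \eqref{recover} says that $\tau\sigma x-x=T\kappa Dx$. As $D$ is a derivation, we get
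\begin{multline}\label{error}
a_1\bullet_\mu(a_2\circ_\mu a_3)-\sigma\big(\tau a_1\bullet(\tau a_2\circ\tau a_3)\big)\\
=\sigma\Big(\tau a_1\bullet T\kappa\big(Z_\eta a_2\circ\tau a_3+\tau a_2\circ Z_\eta a_3\big)\Big),
\end{multline}
and similarly for the other placement of parentheses. Since (V2)--(V4) hold in $W$, the defect of $\mu$ is the corresponding combination of the right hand sides. That combination makes sense for every $\eta\in\sint A^3$ and is $S$-linear in $\eta$. We define it to be $\Delta(\eta)$. This proves (ii).

\emph{The case $\hbar=0$.} Now $F^m$ is the filtration by degree in $\Sym E$, and $Z_\eta a\in F^1$. If $\circ$ or $\bullet$ is the product, the argument of $\sigma$ on the right of \eqref{error} lies in $F^1$, so that side vanishes.

Suppose that both are brackets, and pass to the functionals $f_i$. For $x\in\sint A^p$ with $p\geq1$, we have $[y(df_i),\kappa x]=\frac1p\iota_ix$. So the linear term of $Z_\eta f_i$ is $-\frac13\kappa\iota_i\eta$. The constant term of $[Z_\eta f_2,\tau f_3]+[\tau f_2,Z_\eta f_3]$ is then
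\[
\tfrac16\iota_3\iota_2\eta-\tfrac16\iota_2\iota_3\eta=\tfrac13\iota_3\iota_2\eta.
\]
Hence the right side of \eqref{error} is $\frac13\iota_1\iota_3\iota_2\eta=\frac13\eta(f_1,f_2,f_3)$. Summing cyclically gives (iii).
\end{proof}

By compatibility with base change, the proposition also holds over complete local rings. Note that if $d\omega=\hbar c$, then $\Phi^\gamma=\omega$, and $\tau$ identifies $(R,\mu)$ with the kernel of $D$ in degree zero.

\section{The symplectic algebroid of a regular bracket}\label{algebroids}

Throughout this section $\pi$ is a regular bracket. Put $C=\wedge P^\vee$ and $\Omega=\wedge P$. Since $P$ is a direct summand of $P^\vee$ over $R$, the algebra $\Omega$ is the subalgebra of $C$ generated by $R$ and $dR$. An element of $\sint C^n$ is determined by its values on functionals, because $dR$ generates $P$. The \emph{bivector} of $\pi$ is the element $h\in\sint C^2$ with $h(f_1,f_2)=\{f_1,f_2\}$. Equivalently, $\hat h$ is the image of the canonical element under $\sint(P\otimes P^\vee)\to\sint(P^\vee\otimes P^\vee)$.

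\subsection{The differential on polyvector fields}

\begin{lemma}\label{differential}
There is at most one differential on the algebra $C$ that commutes with $\partial$ and extends $d:R\to P$. If it exists, it preserves $\Omega$ and $dh=-J_\pi$. It exists if $J_\pi=-\pi^\sharp\chi$ for some $\chi\in\sint\Omega^3$.
\end{lemma}

\begin{proof}
Such a differential is determined on $R$ and $dR$, and so preserves $\Omega$. Two of them differ by a module map $N\to C^2$, that is, by an element of $N^*\otimes C^2$ killed by $\partial$. This is zero by \eqref{inj}.

To compute $dh$, put $L_i=[d,\iota_i]$ and $\iota'=[L_1,\iota_2]$. We have $\iota_ih=-df_i$, so $\iota_1dh=L_1h$. The derivation $\iota'$ has degree $-1$, so it anticommutes with $\iota_3$, and $\iota'df_3=[L_1,L_2]f_3$. Thus
\[
\iota_3\iota_2\iota_1dh=\iota_3L_1\iota_2h+\iota'\iota_3h=-\{f_3,\{f_1,f_2\}\}-[L_1,L_2]f_3=-J_\pi(f_1,f_2,f_3).
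\]

For existence, the map $p\mapsto X_p=\pr p{d(\cdot)}$ embeds $P$ into the conformal derivations of $R$. The commutator of $X_{da_1}$ and $X_{da_2}$ differs from the Hamiltonian derivation of $\br{a_1}{a_2}$ by the Jacobiator. By hypothesis, this difference is the derivation attached to the one-form $\iota_2\iota_1\chi$. By the Leibniz rule, the image of $P$ is therefore closed under commutators. So $P$ is a $\mathrm{Lie}^*$ algebroid which is a bundle. Its Chevalley--Eilenberg complex \cite[\S1.4]{BD} is $\wedge P^\vee=C$, with a differential of the required kind.
\end{proof}

\subsection{The Poincar\'e--Cartan form}

\begin{prop}\label{realization}
Suppose that $J_\pi=-\pi^\sharp\chi$ with $\chi\in\sint\Omega^3$. There is a canonical algebroid $A_\pi\supset\Omega$ with $A_\pi^1/P\cong\I N$, and a canonical nondegenerate $\omega_\pi\in\sint A_\pi^2$ with $d\omega_\pi=\chi$. The pairing defined by $\omega_\pi$ restricts to $\pi$ on $P$.
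\end{prop}

\begin{proof}
\emph{The algebroid.} Let $A$ be the relative jet algebra of $C$ over $\Omega$. This is the universal graded commutative $\Omega$-algebra, with a derivation $\partial$ extending that of $\Omega$, which receives a map of $\Omega$-algebras $j:C\to A$. The map $j$ is not required to commute with $\partial$. Explicitly, $A=\wedge A^1$, where $A^1$ is the quotient of $\I(P^\vee)$ by the submodule generated by the elements $\partial\otimes p-1\otimes\partial p$ with $p\in P$.

By universality, the differential of Lemma \ref{differential} extends to a differential on $A$ commuting with $\partial$ and $j$. There is also an algebra map $q:A\to C$ commuting with $\partial$, such that $qj=1$. The map
\[
\epsilon=\partial j-j\partial:C\to A
\]
is a derivation along $j$. It kills $\Omega$ and commutes with $d$. Every module $M$ has the resolution $0\to\I M\to\I M\to M\to0$, whose first map is $1\otimes m\mapsto\partial\otimes m-1\otimes\partial m$. Comparing these resolutions for $P$ and $P^\vee$ gives exact sequences
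\begin{equation}\label{sequences}
0\to P\to A^1\to\I N\to0,\qquad 0\to\I N\xrightarrow{\ \epsilon\ }A^1\xrightarrow{\ q\ }P^\vee\to0.
\end{equation}
In particular $A^1\cong P\oplus\I N$ is a bundle.

\emph{The form.} Let $M=N\otimes C$ be the module of K\"ahler differentials of $C$ over $\Omega$, with $N$ in degree one. Let $\epsilon_0:C\to M$ be the universal derivation. The operators $d$ and $\partial$ act on $M$, and commute with each other and with $\epsilon_0$. By \eqref{inj}, $\partial$ is injective on $M^2$ and $M^3$. We have $\epsilon=m\epsilon_0$ for a unique map $m:M\to A$ that is linear over $j$, and $m$ commutes with $d$.

Choose a representative of the bivector in $C^2$, again denoted $h$. Then
\begin{equation}\label{hhat}
\hat h=\sum p_i\otimes p^i+\partial b\qquad\text{for some }b\in P^\vee\otimes P^\vee.
\end{equation}
The image of $\hat h$ in $N\otimes P^\vee=M^2$ is $\epsilon_0h$. So the image $\beta$ of $b$ is the unique element of $M^2$ with $\partial\beta=\epsilon_0h$. Define
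\begin{equation}\label{omega}
\omega=\sint(jh+m\beta).
\end{equation}
Adding $\partial x$ to $h$ adds $j\partial x+\epsilon x=\partial jx$ to the integrand, so $\omega$ is well defined.

Choose a representative $\chi\in\Omega^3$. By Lemma \ref{differential}, $dh=\chi+\partial\Theta$ for some $\Theta\in C^3$. Then $\partial d\beta=\epsilon_0dh=\partial\epsilon_0\Theta$, so $d\beta=\epsilon_0\Theta$. Therefore
\[
d(jh+m\beta)=\chi+j\partial\Theta+\epsilon\Theta=\chi+\partial j\Theta,
\]
and $d\omega=\chi$.

\emph{Nondegeneracy.} Let $b^t$ be the flip of $b$, and put $g=-b-b^t$. The integrand of $\hat\omega$ is $(j\otimes j)\hat h+(\epsilon\otimes j)b-(j\otimes\epsilon)b^t$. Subtracting $\partial(j\otimes j)b$ and using \eqref{hhat}, we get
\begin{equation}\label{omegahat}
\hat\omega=\sint\Big(\sum p_i\otimes jp^i+(j\otimes\epsilon)g\Big).
\end{equation}
Since $\hat h$ is antisymmetric, $\partial g=\sum(p_i\otimes p^i+p^i\otimes p_i)$. So the image of $g$ in $N\otimes N$ is killed by $\partial$, and defines a module map $\bar g:N^*\to N$.

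We claim that $\bar g$ is an isomorphism. Let $N'$ be its cokernel, and let $g'$ be the image of $g$ in $P^\vee\otimes N'$. Then $g'$ vanishes in $N\otimes N'$, so it lies in the submodule $P\otimes N'$. Moreover, $\partial g'$ is the image of $\sum p_i\otimes p^i$. By \eqref{dual}, this says that the projection $P^\vee\to N'$ is zero. Hence $\bar g$ is a surjection between projective $R$-modules of the same finite rank, which proves the claim.

Regard $\hat\omega$ as a map $(A^1)^\vee\to A^1$ by contracting with its second factor. As $q\epsilon=0$, formula \eqref{omegahat} shows that $\hat\omega\circ q^\vee$ is the inclusion $P\to A^1$. By \eqref{sequences} and \eqref{omegahat}, the induced map on the quotients by $P$ is $\I\bar g:\I(N^*)\to\I N$. So $\hat\omega$ is an isomorphism. Its inverse sends $p\in P$ to $q^\vee p$, which means that the resulting pairing restricts to $\pi$ on $P$.
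\end{proof}

\subsection{Proofs of Theorem \ref{regular} and Corollary \ref{generic}}

\begin{proof}[Proof of Theorem \ref{regular}]
Apply Proposition \ref{realization} with $\chi=0$, and put $A=A_\pi$ and $E=A^1$. The K\"ahler differentials of $A$ over $\Omega$ form a differential graded module $A\otimes(E/P)$, so $E/P$ has a flat connection over $A$. By Lemma \ref{anlemma},
\[
\alpha(E)=\an(P)+\an(E/P)=0\qquad\text{in }H^3(\sint A).
\]
We can therefore choose $\Phi$ with $c=0$. Since $d\omega_\pi=0$, Proposition \ref{fedprop} over $\K\fph$ gives a quantization.
\end{proof}

\begin{proof}[Proof of Corollary \ref{generic}]
Let $\mathbb F$ be the fraction field of $R$. The ring $\mathbb F[\partial]$ is left and right Euclidean. So invertible row and column operations bring any matrix over it to a diagonal form whose entries are monic or zero. Only finitely many elements of $\mathbb F$ occur in these operations and their inverses. The same is thus true over $R$ after inverting one element.

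Pull the pairing back to the free module $M$ on the differentials of a finite set of generators, and diagonalize $M\to M^\vee$ in this way. The kernel is spanned by basis vectors, so $P$ is free, and it remains so under further localization. Now diagonalize the injective map $P\to P^\vee$ between free modules of equal rank. Then $N$ is a finite sum of quotients of $R[\partial]$ by monic operators, so it is free of finite rank over $R$. The localized algebra is regular with $\an(P)=0$, and Theorem \ref{regular} applies.
\end{proof}

\section{Classification of quantizations}\label{classification}

\subsection{Overview of the correspondence}

Let $(R,\pi_0)$ and $c$ be as in Theorem \ref{main}, so that $\Omega=\Omega_R$. Let $E$ be the symplectic bundle $A^1_{\pi_0}\cong\Omega^1_R\oplus\I N$. We fix a propagator, a connection $\nabla$ on $E$ over the algebroid $\Omega$, and $\Phi$ with $\nabla\Phi=\hbar c$. This is possible by Lemma \ref{anlemma}.

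We give the classical deformation parameter its own name, $s$. Put $S_n=\K[s]/s^n$. A \emph{solution modulo $s^n$} is an $S_n$-bilinear bracket $\pi$ on $R[s]/s^n$ that reduces to $\pi_0$ and satisfies $J_\pi+s\pi^\sharp c=0$. A \emph{formal solution} is a compatible sequence of these.

Any bracket reducing to $\pi_0$ is regular, with $P=\Omega^1_R[s]/s^n$. Indeed, $P\to P^\vee$ is a map of projective $R[s]/s^n$-modules with a left inverse modulo $s$, so it has a left inverse. Its cokernel is finitely generated because it is so modulo $s$. For a solution, Proposition \ref{realization} therefore gives $A_\pi$ and $\omega_\pi$, with $d\omega_\pi=sc$. They are compatible with reduction in $n$.

A \emph{frame} of $\pi$ is an isomorphism of symplectic bundles $y:A^1_\pi\to E[s]/s^n$ that is the identity modulo $s$. If $\pi$ extends modulo $s^{n+1}$, then so does any frame. To see this, lift it as a module map. The lift changes the pairing by $1+s^nX$ with $X$ self-adjoint, and we correct it by $1-\frac12s^nX$.

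For a framed solution, apply Proposition \ref{fedprop} over $S_n\fph$, using the images of $\nabla$ and $\Phi$ under $\Omega\to A_\pi$. We obtain a structure $\mu_\pi(s,\hbar)$ with the following properties:
\begin{equation}\label{family}
\mu_\pi(s,0)\text{ is the algebra $R[s]/s^n$ with bracket }\pi;\qquad\mu_\pi\text{ has defect }(\hbar-s)\Delta_\pi(c).
\end{equation}
Hence
\[
Q(\pi)=\mu_\pi(\hbar,\hbar)
\]
is a quantization modulo $\hbar^n$. A framed formal solution gives a quantization.

We next define gauge transformations. Let $\Der R$ be the space of derivations of $R$ commuting with $\partial$. Let $\pi$ be a formal solution and $\xi\in s^n\Der R$ with $n\geq1$. Write $i_\xi$ and $L_\xi$ for contraction and Lie derivative, and put
\[
\phi=e^{L_\xi},\qquad B=\frac{e^{L_\xi}-1}{L_\xi}\,i_\xi c,\qquad\text{so that}\qquad dB=\phi c-c.
\]
Let $C$ and $h$ belong to the transported bracket $\phi_*\pi$. Then $dh=s\phi c$, so $d(h-sB)=sc$. Subtracting $s\hat B$ from the canonical element of $\sint(P\otimes C^1)$ gives the canonical element of another perfect pairing of $P$ with $C^1$. Its restriction to $P$ is skew, because $\hat h-s\hat B$ is antisymmetric. We call this bracket $\pi^\xi$.

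By construction, $\pi^\xi$ has the same algebras $\Omega\subset C$ as $\phi_*\pi$, and has bivector $h-sB$. It is a solution by Lemma \ref{differential}, and $\pi^\xi\equiv\phi_*\pi$ modulo $s^{n+1}$. Since $\epsilon_0$ kills $\Omega$, formula \eqref{omega} shows that $\phi$ extends to an isomorphism of algebroids
\begin{equation}\label{transport}
\phi:A_\pi\to A_{\pi^\xi},\qquad\text{with}\qquad\omega_{\pi^\xi}=\phi\,\omega_\pi-sB.
\end{equation}
This isomorphism is the identity modulo $s^n$.

\begin{defn}\label{gaugedef}
A formal solution $\pi'$ is \emph{gauge equivalent} to $\pi$ if it is the limit of the sequence $\pi,\ \pi^{\xi_1},\ (\pi^{\xi_1})^{\xi_2},\dots$ for some $\xi_n\in s^n\Der R$.
\end{defn}

The proof below shows that this is an equivalence relation. For $c=0$ it is conjugacy by automorphisms that are the identity modulo $s$, since these are exactly the products $\cdots e^{\xi_2}e^{\xi_1}$. Theorem \ref{main} follows from two propositions.

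\begin{prop}\label{extension}
Let $\pi$ be a framed solution modulo $s^n$, and let $\nu$ be a quantization modulo $\hbar^{n+1}$ extending $Q(\pi)$. Then $\pi$ extends to a framed solution $\pi'$ modulo $s^{n+1}$ such that $Q(\pi')$ is the conjugate of $\nu$ by $1+\hbar^n\psi$, for some $\K$-linear map $\psi:R\to R$.
\end{prop}

\begin{prop}\label{gauge}
Let $\pi$ be a framed formal solution, and let $\xi=s^n\psi$ with $\psi\in\Der R$ and $n\geq1$. Give $\pi^\xi$ any frame congruent to that of $\pi$ modulo $s^n$. Then there is an isomorphism $Q(\pi)\to Q(\pi^\xi)$ congruent to $1+\hbar^n\psi$ modulo $\hbar^{n+1}$.
\end{prop}

\subsection{Proof of Theorem \ref{main}}

Start from $\pi_0$ and apply Proposition \ref{extension} repeatedly. This shows that every quantization, formal or modulo $\hbar^n$, is isomorphic to some $Q(\pi)$. The same proposition shows that $\pi$ extends by one order if $Q(\pi)$ does. The converse holds because frames extend.

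Proposition \ref{gauge} with $n=1$ and $\psi=0$ shows that the isomorphism class of $Q(\pi)$ does not depend on the frame. For a sequence as in Definition \ref{gaugedef}, choose the frames so that the $n$th step does not change them modulo $s^n$. The isomorphisms of Proposition \ref{gauge} then have a convergent product. So gauge equivalent solutions give isomorphic quantizations.

Conversely, let $\Psi:Q(\pi)\to Q(\pi')$ be an isomorphism. Suppose that the framed solutions agree modulo $s^n$, and that $\Psi\equiv1+\hbar^n\psi$ modulo $\hbar^{n+1}$. This holds for $n=1$. Then $\mu_{\pi'}-\mu_\pi=s^nX(s,\hbar)$ for some $X$, and $Q(\pi')-Q(\pi)\equiv\hbar^nX(0,0)$ modulo $\hbar^{n+1}$. By \eqref{family}, $X(0,0)$ has only a bracket component, which is $\pi'_n-\pi_n$.

Taking the coefficient of $\hbar^n$ in the equations for $\Psi$, we find that $\psi\in\Der R$ and
\[
(\pi'_n-\pi_n)(a,b)=\psi\,\pi_0(a,b)-\pi_0(\psi a,b)-\pi_0(a,\psi b).
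\]
Hence $\pi^\xi\equiv\pi'$ modulo $s^{n+1}$ for $\xi=s^n\psi$. Give $\pi^\xi$ a frame congruent to that of $\pi'$ modulo $s^{n+1}$. Replace $\pi$ by $\pi^\xi$, and compose $\Psi$ with the inverse of the isomorphism in Proposition \ref{gauge}. Our assumptions now hold for $n+1$. By induction, $\pi'$ is gauge equivalent to $\pi$. \qed

\subsection{Proof of Proposition \ref{extension}}

Lift $\nu$ arbitrarily to a structure on $R\fph$. There is a structure $\tilde\mu(s,\hbar)$ on $R[\![s,\hbar]\!]$ with
\[
\tilde\mu\equiv\mu_\pi\pmod{s^n},\qquad\tilde\mu(\hbar,\hbar)=\nu.
\]
Indeed, $\nu$ differs from the restriction to $s=\hbar$ of any lift of $\mu_\pi$ by some $\hbar^nU(\hbar)$, and we add $s^nU(\hbar)$ to that lift.

Let $X(s,\hbar)$ be the defect of $\tilde\mu$, and write $X=X(s,s)+(\hbar-s)X'$. By hypothesis, $X(s,s)\equiv0$ modulo $s^{n+1}$. Multiplication by $\hbar-s$ is injective on power series modulo $s^n$. So \eqref{family} gives $X'\equiv\Delta_\pi(c)$ modulo $s^n$. Setting $\hbar=0$, we gain one order:
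\begin{equation}\label{gain}
X(s,0)\equiv-s\,\Delta_\pi(c)|_{\hbar=0}\pmod{s^{n+1}}.
\end{equation}
Now apply Proposition \ref{fedprop}(iii). Modulo $s^{n+1}$, the structure $\tilde\mu(s,0)$ is a commutative differential algebra with a bracket, and the Jacobiator of this bracket is $-s\pi^\sharp c$.

This differential algebra equals $R[s]/s^n$ modulo $s^n$. The preimage of the subalgebra $R$ is a square-zero extension of $R$, which splits by formal smoothness. So conjugation by some $1+s^n\psi$ makes the unit, product and derivation the standard ones modulo $s^{n+1}$. Conjugate $\tilde\mu$ by $1+s^n\psi$ and $\nu$ by $1+\hbar^n\psi$. The two defining properties of $\tilde\mu$ are preserved, and hence so is \eqref{gain}. The bracket $\pi'$ of $\tilde\mu(s,0)$ is now a solution modulo $s^{n+1}$ extending $\pi$.

Extend the frame to $\pi'$. The structures $\mu_{\pi'}$ and $\tilde\mu$ agree modulo $s^n$, and they agree modulo $(\hbar,s^{n+1})$. Hence they agree modulo $(s^n\hbar,s^{n+1})$. Setting $s=\hbar$ gives $Q(\pi')\equiv\nu$ modulo $\hbar^{n+1}$. \qed

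\subsection{Proof of Proposition \ref{gauge}}

Set $s=\hbar$. We work modulo an arbitrary power of $\hbar$; all the formulas are compatible with reduction.

\emph{Lifting $\phi$.} By Lemma \ref{presentation}, $i_\xi$ extends to a derivation of the Weyl algebra of $E$ over $\Omega$, killing $E$. The derivation $L=[\nabla,i_\xi]$ extends $L_\xi$ and maps $F^m$ into $\hbar^nF^m$. It satisfies
\[
[L,\nabla]=\ad(i_\xi\Phi),\qquad L\Phi=\nabla i_\xi\Phi+\hbar\,i_\xi c.
\]
Put $\Gamma=\frac{e^L-1}{L}\,i_\xi\Phi\in\hbar^nF^2\LL^1$. Then
\begin{equation}\label{cartan}
e^L\nabla e^{-L}=\nabla^\Gamma,\qquad e^L\Phi=\Phi^\Gamma+\hbar B.
\end{equation}
To check this, replace $\xi$ by $u\xi$ and differentiate in $u$. We have $\dot\Gamma=e^{uL}i_\xi\Phi$. Both sides of the first identity have derivative $\ad\dot\Gamma$, and then both sides of the second have derivative $\nabla^\Gamma\dot\Gamma+\hbar\dot B$.

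The maps $e^L$ and $\phi:A_\pi\to A_{\pi^\xi}$ agree on $\Omega$. They combine to an isomorphism $\tilde\phi$ between the Weyl algebras over $A_\pi$ and $A_{\pi^\xi}$. Let $\gamma$ and $\gamma''$ be the Fedosov elements of $\pi$ and $\pi^\xi$, and put $\gamma'=\Gamma+\tilde\phi\gamma$. By \eqref{cartan} and \eqref{transport}, $\tilde\phi$ carries $\nabla^\gamma$ to $\nabla^{\gamma'}$, and
\[
\Phi^{\gamma'}=\phi\,\omega_\pi-\hbar B=\omega_{\pi^\xi}=\Phi^{\gamma''}.
\]
The framed solutions agree modulo $\hbar^n$, so $\gamma'\equiv\gamma''$ modulo $\hbar^n$. Fedosov elements have no component in $\Sym^0E$. The component of $\gamma'$ there is divisible by $\hbar^{n+1}$, by the bounds on $L$ and $\Gamma$. Thus $\gamma'-\gamma''\in\hbar^nF^1$.

\emph{Comparing the two connections.} An element $v\in\hbar^nF^2\LL^0$ acts on $\LL^1$ by
\[
v*\gamma'=e^{\ad v}\gamma'-\frac{e^{\ad v}-1}{\ad v}\nabla v.
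\]
This conjugates $\nabla^{\gamma'}$ by $e^{\ad v}$. It replaces $\Phi^{\gamma'}$ by $e^{\ad v}\Phi^{\gamma'}$, which equals $\Phi^{\gamma'}$ because that element is central.

Suppose that $x=\gamma'-\gamma''$ lies in $\hbar^nF^m$, with $m\geq1$. The equation $\nabla^{\gamma''}x+\frac12[x,x]=0$ gives $\delta x\in\hbar^nF^m$. So $x\equiv\delta\kappa x$ modulo $\hbar^nF^{m+1}$. For $v=-\kappa x\in\hbar^nF^{m+1}$ we get
\[
v*\gamma'\equiv\gamma'+\delta v\equiv\gamma''\pmod{\hbar^nF^{m+1}}.
\]
Iterating, we obtain a convergent product $V$ of automorphisms $e^{\ad v}$ that carries $\nabla^{\gamma'}$ to $\nabla^{\gamma''}$. Since $A$ is central, $V-1$ takes values in $\hbar^nF^1$.

So $V\tilde\phi$ identifies the two algebras of flat sections, and $a\mapsto\sigma V\tilde\phi\,\tau a$ is an isomorphism $Q(\pi)\to Q(\pi^\xi)$. We have $V\tilde\phi\,\tau a\equiv\phi a+(\tau a-a)$ modulo $\hbar^nF^1$. As $\sigma(\tau a-a)=0$ and $\sigma F^1\subset\hbar R\fph$, this isomorphism is congruent to $\phi$ modulo $\hbar^{n+1}$. \qed

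\section{Examples}\label{examples}

For a smooth affine variety $Y$, let $R=\mathcal O(\mathcal JY)$ be the algebra of functions on its arc space. By the universal property of arcs, $R$ is formally smooth and $\Omega^1_R=\I(R\otimes_{\mathcal O(Y)}\Omega^1_Y)$.

\subsection{Hamiltonian operators}

\begin{proof}[Proof of Corollary \ref{operators}]
Here $\Omega^1_R$ is free on the $du_i$. Let $p^i$ be the dual basis, and write $\br{u_i}{u_j}=H_{ji}(\lambda)$, of degree $k$ in $\lambda$. The map to the dual bundle sends $du_j$ to $\sum_iH_{ji}(\partial)p^i$. As the leading coefficient is invertible, this map is injective, and its cokernel is free over $R$ on the $\partial^lp^i$ with $l<k$. So $R$ is elliptic, and $\Omega^1_R\oplus\I N$ is free. Theorem \ref{main} applies with $c=0$, and $\pi=\pi_0$ is a solution.
\end{proof}

\subsection{Poisson varieties of constant rank}

Let $i_\partial$ denote contraction with $\partial$ on $\Omega_R$, so that $[d,i_\partial]=\partial$.

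\begin{lemma}\label{chern}
Let $M$ be a finitely generated projective $R$-module with a connection of curvature $F$. Then $\an(\I M)$ is represented by $-\frac14\sint i_\partial\tr F^2$.
\end{lemma}

\begin{proof}
Put $V=M\oplus M^*$, with its symplectic form $(\cdot,\cdot)$, connection $\nabla$ and curvature $F_V$. Put $\nabla_\partial=[\nabla,i_\partial]$, so that $[\nabla_\partial,\nabla]=i_\partial F_V$. The formula $G(v,w;z)=z^{-1}(e^{z\nabla_\partial}v,w)$ defines a propagator on $\I V$, for which $v_{(-1)}w=vw+\hbar(\nabla_\partial v,w)$. Since $\nabla$ is a derivation of the $(-1)$-product, in the Weyl algebra we have
\[
\nabla(vw)=(\nabla v)w+v\nabla w+\hbar\big((i_\partial F_V)v,w\big).
\]
The element $vw\in\Sym^2V$ acts on $V$ by $X=(v,\cdot)w+(w,\cdot)v$, and $\tr(XX')=-2(X'v,w)$ for $X'\in\mathfrak{sp}(V)$. Take $\Phi=\sint F_V$. The Bianchi identity gives $c=-\frac12\sint\tr(F_V\,i_\partial F_V)=-\frac12\sint i_\partial\tr F^2$, and $\an(\I M)=\frac12[c]$.
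\end{proof}

\begin{coro}
Let $Y$ be a smooth affine Poisson variety of constant rank, and let $\mathcal F$ be the tangent bundle of its symplectic foliation. If $\mathrm{ch}_2(\mathcal F)=0$ in $H^4_{\rm dR}(Y)$, then $\mathcal O(\mathcal JY)$ has a quantization.
\end{coro}

\begin{proof}
Here $P=\I(R\otimes_{\mathcal O(Y)}\mathcal F^*)$ and $N=0$. The operator $\sint i_\partial$ takes exact forms to exact forms. Apply Lemma \ref{chern} and Theorem \ref{regular}.
\end{proof}

For comparison with \cite[Theorem 1.2]{BN}, we spell out Theorem \ref{main} when $N=0$. Equation \eqref{master} becomes the linear equation $d\omega_\pi=\hbar c$. By \eqref{transport}, a gauge transformation adds to $\omega_\pi$ the exact form $d\,\frac{e^{L_\xi}-1}{L_\xi}i_\xi\omega_\pi$, whose leading term is an arbitrary exact form. So the quantizations exist exactly when $[c]=0$, and their classes then form a torsor for $\hbar H^2(\sint\Omega_R)\fph$.

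For an arc space, $H^\bullet(\Omega_R)=H^\bullet_{\rm dR}(Y)$ by rescaling arcs. The operator $\partial$ is injective in positive degrees and null-homotopic. Hence
\[
H^n(\sint\Omega_R)\cong H^n_{\rm dR}(Y)\oplus H^{n+1}_{\rm dR}(Y)\qquad\text{for }n\geq2,
\]
with the second summand embedded by $\sint i_\partial$. For symplectic $Y$, the class $[c]$ is thus a nonzero multiple of $\mathrm{ch}_2(Y)$, and the torsor is for $\hbar\big(H^2_{\rm dR}(Y)\oplus H^3_{\rm dR}(Y)\big)\fph$. The summand $H^2_{\rm dR}(Y)$ records deformations of the symplectic form. It is absent from \cite{BN}, where the cohomology is computed on $\mathbb A^1$ without imposing translation invariance.

\subsection{Khan's example}\label{khan}

Let $R$ be the algebra of differential polynomials in six variables: a Virasoro field $T$ of central charge zero, $\mathfrak{sl}_2$ currents $J_e,J_h,J_f$ of level zero, and primary fields $X,Y$ of weights $\frac12,\frac52$. The fields $X,Y$ commute with themselves and with the currents, and $\br XY$ is the quadratic Casimir $Z$ of the currents. By \cite[Theorem 1.2]{Kh}, $R$ has no quantization. By Corollary \ref{generic}, some $R[a^{-1}]$ has one.

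The radical of this bracket is zero. To see this, work over the fraction field with the basis $dT,dZ,dJ_e,dJ_f,dX,dY$. The last four have an invertible matrix of pairings, and $dZ$ pairs nontrivially with $dT$ only. Pair an element of the radical with $dZ$, then with those four, and then with $dT$. This shows that all its components vanish.

So $R$ is formally smooth, and $P=\Omega^1_R$ is free. Also $H^3(\sint\Omega_R)=0$, so every anomaly class vanishes, and $\pi_0$ solves \eqref{master} with $c=0$. The only hypothesis of Theorems \ref{main} and \ref{regular} that fails is that $N$ be finitely generated and projective over $R$.

\end{document}
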